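\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\bL}{\bar{\mathcal L}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{SLE as the Equilibrium of a Stochastic Flow of Weldings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We add to Malliavin's Brownian motion on circle homeomorphisms a drift down the gradient of the Loewner energy, and start it from the welding of a round circle. For every $0<\kappa\le 8/3$, with the corresponding strength of the drift, we construct a solution in the space of univalent functions and prove that it converges in law to the Riemann map of the SLE$(\kappa)$ loop.
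\end{abstract}
\maketitle

\section{Introduction}

Conformal welding turns a random homeomorphism of the circle into a random loop, and two ways of choosing the homeomorphism have been pursued. Astala, Jones, Kupiainen and Saksman \cite{AJKS} built it from the exponential of the Gaussian free field. Sheffield \cite{Sh} showed that a two-sided form of their construction gives SLE; see \cite{AHS,FS} for loops. Earlier, Malliavin \cite{M} had obtained the homeomorphism from a stochastic flow, the Brownian motion of the Weil--Petersson metric, whose weldings were studied in \cite{AMT1,AMT2}. Airault and Malliavin \cite{AM} sought an equilibrium measure for this flow with a drift, and \cite{AJKS} asks how the two constructions are related. In this paper we show that the flow with drift, started from a circle, produces SLE.

Let $\Sigma$ be the set of univalent maps
$$f(z)=z^{-1}+b_1z+b_2z^2+\cdots,\qquad z\in\D .$$
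It is compact for locally uniform convergence. By a \emph{polynomial} on $\Sigma$ we mean a polynomial in the $b_k$ and $\bar b_k$. We expand the Schwarzian derivative as $Sf=\sum_{n\ge2}S_nz^{n-2}$, so that $S_2=-6b_1$. If $f$ and $h$ are Riemann maps onto the two sides of a Jordan curve, its welding is $\phi=f^{-1}\circ h$. The flow is
\begin{equation}\label{flow}
d\phi=\sum_{n\ge2}\frac{\phi^{1-n}\circ dB_n-\phi^{1+n}\circ d\bar B_n}{\sqrt{n^3-n}}
-\frac{c_L}{12}\sum_{n\ge2}\frac{\bar S_n\phi^{1-n}-S_n\phi^{1+n}}{n^3-n}\,dt .
\end{equation}
Here the $B_n$ are independent complex Brownian motions with $\E|B_n(t)|^2=2t$, and $\circ$ denotes the Stratonovich integral. The first sum is Malliavin's noise. The second is $-c_L/24$ times the Weil--Petersson gradient of the Loewner energy \cite{Wa}.

Vector fields on the circle act on $f$ through Kirillov's derivations $\cL_n,\bL_n$, which we recall in Section \ref{s:bel}. Thus \eqref{flow} is a closed equation for $f$, with generator
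\begin{equation}\label{gen}
\cG=\sum_{n\ge2}\frac{\cW_n\bL_n+\bar\cW_n\cL_n}{n^3-n},\qquad \cW_n=\cL_n-\frac{c_L}{12}S_n .
\end{equation}
By a \emph{solution} we mean a continuous process $f_t\in\Sigma$ such that $F(f_t)-\int_0^t\cG F(f_\tau)\,d\tau$ is a martingale for every polynomial $F$.

Let $\mu_\kappa$ be the SLE$(\kappa)$ loop measure of Werner and Zhan \cite{We,Z}. Normalize a loop by a similarity so that the Riemann map of its exterior, uniformly rotated, belongs to $\Sigma$. Dividing $\mu_\kappa$ by the similarity group in this way gives a probability measure $\bP_\kappa$ on $\Sigma$; see Section \ref{s:uniq}. We prove:

\begin{theorem}\label{main}
Let $0<\kappa\le8/3$ and $c_L=13+6(\kappa/4+4/\kappa)$, so that $c_L$ ranges over $[26,\infty)$. Equation \eqref{flow} has a solution $(f_t)_{t\ge0}$ with $f_0(z)=1/z$ whose law at time $t$ converges weakly to $\bP_\kappa$ as $t\to\infty$.
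\end{theorem}

In particular $c_L=26$ yields Werner's measure on self-avoiding loops. We write $c_M=26-c_L\le0$ for the central charge of SLE$(\kappa)$.

The solution is an infinite volume limit of periodic systems, and the convergence holds for every limit obtained in Section \ref{s:ex}. We do not prove that the martingale problem has only one solution, and we do not study the boundary behaviour of $f_t$. We expect the theorem to hold for all $\kappa\le4$. The restriction to $\kappa\le 8/3$ comes from the lower bound on the entropy in Section \ref{s:ent}.

Earlier work concerns the equilibrium itself. The Loewner energy is the Onsager--Machlup functional of $\mu_\kappa$ \cite{CW}. Integration by parts formulas for $\mu_\kappa$, and the use of the Virasoro algebra to determine its moments, are due to Chavez and Pickrell \cite{CP}, Baverez and Jego \cite{BJ1,BJ2} and Gordina, Qian and Wang \cite{GQW}. Section \ref{s:uniq} adapts their ideas. The closest result is that of Cai \cite{Cai}, who uses a Dirichlet form to build a Weil--Petersson diffusion reversible for the SLE welding, and proves its ergodicity in $L^2$. That construction takes SLE as its input, and an $L^2$ statement says nothing about a circle as initial curve. Our construction makes no use of SLE, which enters only when the limit is identified.

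The proof follows Holley's principle \cite{Ho} that a bounded entropy cannot be dissipated for ever. Boundary terms defeat this principle on the hyperbolic plane. We therefore measure entropy on large closed surfaces, in the spirit of sofic entropy \cite{Bo}. There the Bers embedding is a bounded domain, and this bounds the entropy. That the Bers coordinates carry central charge $26$ is suggested by the determinant formula of McIntyre and Teo \cite{MT}; we prove the form we need directly. Classical facts on quasiconformal maps and Teichm\"uller space can be found in \cite{AIM,L}.

\section{Beltrami equation}\label{s:bel}

For $f\in\Sigma$ put $\Omega=f(\D)$, $K=\C\setminus\Omega$ and
$$a(f)=\sum_k k|b_k|^2=1-|K|/\pi,\qquad T_\rho(f)=\int_{\rho<|z|<1}|f'|^2dA .$$
We write $s=|z|^2$ and $d=\log\frac1{1-s}$. Let $\Sigma_r$ consist of the $f\in\Sigma$ with an $e^{2r}$-quasiconformal extension. By higher integrability of quasiconformal maps,
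\begin{equation}\label{hi}
\int_{\rho<|z|<1}(1+d)|f'|^2dA\to0\quad\text{as }\rho\to1,\text{ uniformly on }\Sigma_r .
\end{equation}

An infinitesimal Beltrami coefficient $\mu$ on $\D$ moves the disc by a field $u$ tangent to the circle, with $\bar\partial u=\mu$. It moves the plane by a field $V$ with $\bar\partial V=f_*\mu$. The Riemann map changes by
\begin{equation}\label{var}
\dot f=V\circ f-f'u .
\end{equation}
The harmonic coefficients $\mu_n=\frac12(n^3-n)(1-s)^2\bar z^{n-2}$, $n\ge2$, are orthogonal for the Weil--Petersson norm
$$\|\mu\|^2=\frac2\pi\int|\mu|^2(1-s)^{-2}dA .$$
They satisfy $\|\mu_n\|^2=n^3-n$ and $\int\mu_nz^{m-2}dA=\pi\delta_{mn}$. For $\mu=\ep\mu_n$ we take
\begin{equation}\label{u}
u=\ep\bar z^{n-1}p_n(s)-\bar\ep z^{n+1},\qquad p_n=s+n(1-s)+\tfrac12n(n-1)(1-s)^2 .
\end{equation}
On the circle this is the field in \eqref{flow}. Note that $u(0)=\partial u(0)=0$.

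Let $[\,\cdot\,]_+$ denote removal of the polar part at $z=0$. We take
\begin{equation}\label{V}
V[\mu](w)=-\frac1\pi\int_\D\mu(z)\Big[\frac{f'(z)^2}{f(z)-w}\Big]_+dA(z),\qquad V_n=V[\mu_n].
\end{equation}
Define polynomials $P_n$ by $f'(z)^2/(f(z)-w)=z^{-3}+wz^{-2}-\sum_{n\ge1}P_n(w)z^{n-2}$. Thus
$$P_1=-w^2+3b_1,\qquad P_2=-w^3+4b_1w+5b_2,$$
and $V_n=P_n$ on $K$. With these choices \eqref{var} reads $\dot f=\ep\cL_nf+\bar\ep\bL_nf$, where
\begin{equation}\label{L}
\cL_nf=P_n(f)-z^{1-n}f',\qquad\bL_nf=z^{n+1}f'+\delta_{n1}.
\end{equation}
These formulas, now for all $n\ge1$, define mutually conjugate derivations of the polynomials. Let $\cN$ be the derivation with $\cN b_k=(k+1)b_k$ and $\cN\bar b_k=-(k+1)\bar b_k$. Then $\cL_1,\bL_1,\cN$ generate precomposition by automorphisms of $\D$. The Witt relations hold \cite{KY}, and in particular
\begin{equation}\label{witt}
[\cL_1,\cL_n]=(1-n)\cL_{n+1},\qquad[\cL_n,\bL_n]=2n\cN,\qquad[\bL_1,\cL_2]=3\cL_1 .
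\end{equation}
Since $\cL_1Sf=-(Sf)'$, we also have $[\cL_1,\cW_n]=(1-n)\cW_{n+1}$.

A \emph{test function} is a polynomial in the $b_k,\bar b_k$ and the moments $\int_Kw^j\bar w^k\,dA$. The derivations act on test functions, with the points of $K$ moving by $P_n$. Put
$$k_F(z)=\frac1\pi\sum_{n\ge2}(\cL_nF)z^{n-2},$$
so that the complex linear derivative of $F$ along a harmonic $\mu$ is $\int\mu k_F\,dA$. By \eqref{L},
$$\sum_{n\ge2}\cL_nf(\zeta)z^{n-2}=-\Big[\frac{f'(z)^2}{f(z)-f(\zeta)}-\frac{f'(\zeta)}{z-\zeta}\Big]_+ .$$
Cauchy's estimate in $\zeta$ therefore gives, for polynomials $F$,
\begin{equation}\label{ker}
|k_F|\le C_F\big(1+|f'|^2\,1_{\{|z|>1/2\}}\big).
\end{equation}
For $F=|K|$ we have $\pi k_F=-\big[f'^2\int_K(f-w)^{-2}dA(w)\big]_+$. Since $\operatorname{dist}(f(z),K)\ge c(1-s)^2$, the bound \eqref{ker} holds in this case with an extra factor $1+d$.

We sum the series \eqref{gen} as follows. Cutting a harmonic coefficient off at $|z|=\rho$ and projecting back multiplies its $n$th mode by
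$$t_n(\rho)=\tfrac12(n^3-n)\int_0^{\rho^2}(1-s)^2s^{n-2}ds .$$
These numbers decay exponentially in $n$ and increase to $1$ as $\rho\to1$. Let $\cG^\rho$ be \eqref{gen} with the factors $t_n(\rho)$ inserted.

\begin{lemma}\label{l:gen}
For a polynomial $F$, the functions $\cG^\rho F$ are continuous on $\Sigma$ and converge boundedly to a limit $\cG F$. Moreover $|\cG F-\cG^\rho F|\le C_FT_\rho+o(1)$, uniformly on $\Sigma$.
\end{lemma}

\begin{proof}
There are three kinds of terms. The drift is $\int_{|z|<\rho}\mu_fk_F\,dA$ plus the corresponding conjugate term, where
\begin{equation}\label{drift}
\mu_f=-\frac{c_L}{24}(1-s)^2\,\overline{Sf}.
\end{equation}
By Nehari's theorem $|\mu_f|\le c_L/4$. The products of first derivatives are combinations of integrals $\int_{|z|<\rho}(1-s)^2k_{F_1}\overline{k_{F_2}}\,dA$, and $(1-s)^2k_{F_1}$ is bounded. For both kinds the claim follows from \eqref{ker}. Finally
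$$(\cL_n\bL_n+\bL_n\cL_n)b_k=2\cL_n\bL_nb_k-2n(k+1)b_k,$$
and $\bL_nb_k=0$ for $n>k+1$. So these terms converge uniformly.
\end{proof}

We also need one Schiffer variation, along $w^3$. Let $H=\alpha f+\beta$ be a Riemann map, with $f\in\Sigma$, whose image contains $\{|w|>M/2\}$. Put $V^0=w^3$ for $|w|\le M$ and $V^0=M^4w/\bar w^2$ for $|w|>M$, and let $\mu^0=\bar\partial V^0$. Then
\begin{equation}\label{res}
\int\mu^0\psi\,dA=-\pi\lim_{w\to\infty}w^4\psi(w),\qquad\int\mu^0S(H^{-1})\,dA=-6\pi\alpha^2b_1 ,
\end{equation}
for every quadratic differential $\psi$ holomorphic on $H(\D)$.

Deform the plane by $\ep V^0$. Near the circle $u=(\ep H^3-\dot H)/H'$ is holomorphic. It extends meromorphically to $\D$, and then by reflection to the sphere. Since $H^3/H'=-\alpha^2z^{-1}-3\alpha\beta+O(z)$, we get, up to a rotation,
$$u=-\ep(\alpha^2z^{-1}+3\alpha\beta)+\bar\ep(\bar\alpha^2z^3+3\bar\alpha\bar\beta z^2).$$
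Hence $\cV=\partial/\partial\ep$ acts on functions of $f$ as $-\alpha^2\cL_2-3\alpha\beta\cL_1$, and
$$\cV\alpha=4\alpha^3b_1+3\alpha\beta^2,\quad\cV\bar\alpha=0,\quad
\cV\beta=5\alpha^3b_2+9\alpha^2\beta b_1+\beta^3,\quad\cV\bar\beta=3|\alpha|^2\beta .$$
Let $d\lambda=|\alpha|^{-4}dA(\alpha)\,dA(\beta)$ be the left Haar measure of the similarity group. The last four expressions have $\lambda$-divergence $13\alpha^2b_1$. So for smooth compactly supported $\chi(\alpha,\beta)$,
\begin{equation}\label{13}
\int\cV(\chi F)\,d\lambda=-\int\chi\,\big(\alpha^2(\cL_2F+13b_1F)+3\alpha\beta\cL_1F\big)\,d\lambda .
\end{equation}

\section{Existence: periodic weldings}\label{s:ex}

Let $X=\D/\Gamma$ be a closed hyperbolic surface of genus $g$. By residual finiteness its systole can be taken arbitrarily large, and then $g$ is large too. Let $\cQ\cong\C^{3g-3}$ be its space of holomorphic quadratic differentials. Let $dq$ be the Lebesgue measure of the norm $(\int_X|q|^2(1-s)^2dA)^{1/2}$, and put $\|q\|_\infty=\sup(1-s)^2|q|$.

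The Bers embedding identifies Teichm\"uller space with a bounded domain $B\subset\cQ$. Each $q\in B$ is the Schwarzian of a conformal map $h$ of $\D$ onto a quasidisc. The group $G=h\Gamma h^{-1}$ acts on the complementary quasidisc $\Omega$, with quotient $Y$. The welding of $\partial\Omega$ is periodic, in that it conjugates two cocompact Fuchsian groups. We write $d_T$ for the Teichm\"uller distance of $q$ from $0$, and $B_r=\{d_T\le r\}$.

A \emph{frame} is a conformal map $J:\D\to\Omega$. A unique M\"obius postcomposition turns it into some $f_J\in\Sigma$, and $f_J\in\Sigma_r$ if $q\in B_r$. Frames carry an invariant measure $dJ$, which we normalize to project to the area form $(1-s)^{-2}dA$. Modulo $G$ its mass is $|Y|=\pi(g-1)$. Let $P_Y$ be the law of $f_J$ for a uniformly chosen frame. Invariance of $dJ$ gives
\begin{equation}\label{inv}
P_Y(\cN F)=P_Y(\cL_1F)=0 .
\end{equation}

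The periodic Loewner energy $\cI$ is $4/\pi$ times the renormalized volume of the quasi-Fuchsian manifold. We use only the following facts about it \cite{KS,BBB}:
\begin{equation}\label{I}
\cI\ge0,\qquad\cI(0)=0,\qquad d\cI(\mu)=\frac4\pi\re\int_Y\mu\,SJ\,dA .
\end{equation}
By Nehari's theorem $\cI\le Cg\,d_T$.

Fix a small $\delta>0$ and define on $B$ the finite measures
$$dm_0=e^{c_M\cI/24}dq,\qquad dm=e^{-\delta^3g\,d_T}dm_0 .$$
Consider the Dirichlet form $2\int\|\partial v\|^2dm$, taken with the Weil--Petersson metric and its maximal domain. Its semigroup is Markov and conservative. Let $v_t\,dm$ be the evolution of the probability measure which is uniform, with respect to $dq$, on $\{\|q\|_\infty\le\sqrt\delta\}$. Put
$$\nu^{X,\delta}_t=\int P_Y\,v_t\,dm .$$
The following estimate is proved in Sections \ref{s:div}--\ref{s:ent}.

\begin{theorem}\label{est}
Suppose that the systoles of $X_k$ tend to infinity and that $\delta_k\to0$ sufficiently slowly. Then $\nu^k_t=\nu_t^{X_k,\delta_k}$ satisfies the following, for every polynomial $F$ and every $T>1$.
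\begin{enumerate}
\item[(a)] $\nu_0^k$ tends to the point mass at $1/z$, and uniformly for $t\le T$,
$$\nu^k_t(F)-\nu^k_0(F)-\int_0^t\nu^k_\tau(\cG F)\,d\tau\to0 .$$
\item[(b)] $\lim_{\rho\to1}\limsup_k\sup_{t\le T}\nu^k_t(T_\rho)=0$.
\item[(c)] $\limsup_k\int_1^T|\nu^k_t(\cW_2F)|^2dt\le C\sup|F|^2$, with $C$ independent of $T$.
\end{enumerate}
\end{theorem}

This yields the solution. By (a), a subsequence of $\nu^k_t$ converges for every $t$ to some $\nu_t$. The function $\cG F$ need not be continuous. However, (b) and Lemma \ref{l:gen} allow us to replace it by $\cG^\rho F$ and pass to the limit. Thus
\begin{equation}\label{FP}
\nu_t(F)=F(1/z)+\int_0^t\nu_\tau(\cG F)\,d\tau .
\end{equation}

In the coordinates $b_k$, the operator $\cG$ is a diffusion operator with bounded Borel coefficients. The superposition principle \cite{Fi} says that in $\mathbb R^N$ a solution of the Fokker--Planck equation of such an operator is the flow of marginals of a martingale solution. Apply it to the projection of $\nu_t$ on $(b_1,\dots,b_N)$, whose coefficients are conditional expectations of the original ones. The resulting processes are tight as $N\to\infty$, and every limit has marginals $\nu_t$. The conditional expectations converge in $L^1(\nu_t\,dt)$, and continuous cylinder functions are dense in that space. So every limit is a solution of \eqref{flow}.

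By \eqref{FP}, the function $t\mapsto\nu_t(\cW_2F)$ is Lipschitz. By (c) it is square integrable, so it tends to zero. Together with \eqref{inv}, this shows that every limit point $\nu$ of $\nu_t$ as $t\to\infty$ satisfies
\begin{equation}\label{ward}
\nu(\cN F)=\nu(\cL_1F)=\nu(\cW_2F)=0\qquad\text{for all polynomials }F .
\end{equation}
Since $\Sigma$ is compact, Theorem \ref{main} now follows from Proposition \ref{p:uniq} below.

\section{Uniqueness of the equilibrium}\label{s:uniq}

\begin{proposition}\label{p:uniq}
$\bP_\kappa$ is the only probability measure on $\Sigma$ satisfying \eqref{ward}.
\end{proposition}

\begin{proof}
\emph{There is at most one solution.} On the holomorphic polynomials $\C[b_1,b_2,\dots]$ define
$$L_{-1}=-\cL_1,\quad L_{-2}=-\cW_2,\quad L_0=\cN,\quad L_1=\bL_1,\quad L_2=\bL_2 .$$
We have $\bL_1b_1=0$ and $\bL_2b_1=-1$. Hence \eqref{witt} gives $[L_0,L_j]=-jL_j$ and
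$$[L_1,L_{-1}]=2L_0,\quad[L_1,L_{-2}]=3L_{-1},\quad[L_2,L_{-1}]=3L_1,\quad[L_2,L_{-2}]=4L_0+\tfrac12c_L .$$
Also $L_0,L_1,L_2$ annihilate $1$.

These rules determine all the constants $L_{j_1}\cdots L_{j_l}L_{-i_1}\cdots L_{-i_m}1$ with indices in $\{1,2\}$ and $\sum j=\sum i=N$. The constants are therefore the Gram entries, at level $N$, of the irreducible Virasoro module of central charge $c_L$ and highest weight $0$. For $c_L>1$ this module has character $\prod_{n\ge2}(1-x^n)^{-1}$ \cite{IK}. This is also the character of $\C[b_1,b_2,\dots]$ graded by $\cN$. Comparing ranks, we see that the vectors $L_{-i_1}\cdots L_{-i_m}1$ span all holomorphic polynomials.

For holomorphic polynomials $F_1,F_2$, \eqref{ward} says that $\nu(L_{-j}F_1\cdot\overline{F_2})=\nu(F_1\,\overline{L_jF_2})$. It also says that $\nu(F_2)$ is the constant term of $F_2$. So all moments of $\nu$ are determined.

\smallskip
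\emph{The measure $\bP_\kappa$ is well defined.} We show that the loops in a fixed disc with diameter at least $1$ have finite $\mu_\kappa$-mass. Let $\mathcal M$ be the Minkowski content of the loop, of dimension $D=1+\kappa/8$. By \cite[Theorem 4.2]{Z},
$$\mu_\kappa(d\gamma)\,\mathcal M(dx)\,\mathcal M(dy)=|x-y|^{2D-4}\,\mathbb P_{x,y}(d\gamma)\,dA(x)\,dA(y),$$
where $\mathbb P_{x,y}$ is two-sided whole-plane SLE through $x$ and $y$. For such a curve through $0$ and $\infty$, Holden and Yuan \cite{HY} prove that the content up to the exit from $B(0,r)$ is less than $tr^D$ with probability at most $C\exp(-ct^{-1/(D-1)})$. Apply a M\"obius map. For $|x-y|\ge1/4$ and $r\le1/16$ we get $\E_{x,y}\,\mathcal M(B(x,r))^{-4}\le Cr^{-8}$, and the same bound at $y$.

Let $w_j$ be the $\mathcal M\otimes\mathcal M$-measure of the pairs at distance at least $\frac12-2^{-j-2}$. If $(x,y)$ is counted in $w_{j+1}$, then $w_j\ge\mathcal M(B(x,r))\mathcal M(B(y,r))$ with $r=2^{-j-4}$. So on our set of loops
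$$\int w_0\,d\mu_\kappa<\infty,\qquad\int w_{j+1}w_j^{-2}\,d\mu_\kappa\le C2^{8j},$$
and $Z=\sum_j2^{-9j}w_{j+1}w_j^{-2}$ is integrable. If $Z<1$ and $w_0\le2^{-9}$, induction gives $w_j\le2^{-9(j+1)}$. This is impossible for a loop of diameter at least $1$. Hence $Z\ge1$ or $w_0>2^{-9}$, and both events have finite mass.

Write the uniformly rotated Riemann map of the exterior of the loop as $H=\alpha f+\beta$. By the finiteness just proved and by similarity invariance, $\mu_\kappa$ gives $(\alpha,\beta,f)$ the distribution $\mathrm{const}\cdot\lambda\otimes\bP_\kappa$. Here $\bP_\kappa$ is a rotation invariant probability measure, so $\bP_\kappa(\cN F)=0$.

\smallskip
\emph{The measure $\bP_\kappa$ is a solution.} We use two results from \cite[Sections 2.2 and 3.1]{GQW}, in which $\Lambda^*$ is the normalized Brownian loop measure. If $\psi$ is conformal on a simply connected domain $U$, then on loops in $\psi(U)$ the image of $\mu_\kappa$ has density
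$$\exp\Big(\frac{c_M}2\big(\Lambda^*(\gamma,\psi(U)^c)-\Lambda^*(\psi^{-1}\gamma,U^c)\big)\Big).$$
If $\psi$ varies quasiconformally, with infinitesimal coefficient $\mu$ supported in the exterior of $\gamma$ and off $U$, then the derivative of $\Lambda^*(\psi\gamma,\psi(U)^c)$ is $\frac1{3\pi}\re\int\mu\,S(H^{-1})\,dA$.

Take $\psi=w+\ep V^0$ and $U=\{|w|<M\}$. By \eqref{res} the density is $1-c_M\re(\ep\alpha^2b_1)+o(\ep)$. The same formula, applied to the deformed loops, bounds its $\ep$-derivative uniformly for $(\alpha,\beta)$ in compact sets. We may thus differentiate under the integral, and obtain
$$\int\Big(\cV(\chi F)+\frac{c_M}2\alpha^2b_1\chi F\Big)\,d\lambda\,d\bP_\kappa=0 .$$
Insert \eqref{13}, and choose $\chi$ so that exactly one of $\int\alpha^2\chi\,d\lambda$ and $\int\alpha\beta\chi\,d\lambda$ vanishes. This gives the two remaining identities, because $(13-c_M/2)b_1=-c_LS_2/12$.
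\end{proof}

\section{A divergence formula}\label{s:div}

For a test function $\Psi$ and $n\ge2$, let $\xi_n[\Psi]$ be the $(1,0)$ vector field on $B$ represented by the $G$-invariant Beltrami coefficient $\int\Psi(f_J)\,J_*\mu_n\,dJ$. Its pairing with a quadratic differential $\psi$ on $Y$ is
\begin{equation}\label{pair}
\pi\int_{\mathrm{frames}/G}\Psi(f_J)\,\psi_{n-2}(J)\,dJ ,
\end{equation}
where $\psi_k(J)$ is the $k$th Taylor coefficient of $J^*\psi$. The Teichm\"uller norm of $\xi_n[\Psi]$ is at most $Cn^3\sup|\Psi|$. By \eqref{pair}, its Weil--Petersson norm for $n=2$ satisfies
\begin{equation}\label{wp}
\|\xi_2[\Psi]\|^2\le2\pi|Y|\,P_Y(|\Psi|^2).
\end{equation}

\begin{proposition}\label{p:div}
Fix $r$, $n$ and $\Psi$. As the systole of $X$ tends to infinity,
$$|Y|^{-1}\dv_{m_0}\xi_n[\Psi]=P_Y(\cW_n\Psi)+o(1)\qquad\text{uniformly on }B_r .$$
\end{proposition}

\begin{proof}
Invariance of $dJ$ in \eqref{pair} gives $\xi_n[\cL_1\Psi]=(n-1)\xi_{n+1}[\Psi]$. Likewise \eqref{inv} gives $P_Y(\cW_n\cL_1\Psi)=(n-1)P_Y(\cW_{n+1}\Psi)$. So we may take $n=2$. By \eqref{I}, the derivative of $c_M\cI/24$ along $\xi_2[\Psi]$ is $\frac{c_M}{12}|Y|P_Y(S_2\Psi)$. It remains to prove that
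\begin{equation}\label{leb}
|Y|^{-1}\dv_{dq}\xi_2[\Psi]=P_Y(\cL_2\Psi+13b_1\Psi)+o(1).
\end{equation}

\emph{Lifting the field.} Let $E$ be the space of conformal maps $h$ of $\D$ with $Sh\in B$ and $\infty\in\Omega$. It has coordinates $q$ and $j=(h(0),h'(0),h''(0))$. Give it the volume $|h'(0)|^{-6}dj\,dq$. On each fibre this is Haar measure of the M\"obius group. It is therefore invariant under $h\mapsto h\circ\gamma$ for $\gamma\in\Gamma$, and it does not depend on the choice of base point in $\D$.

Write the uniformly rotated Riemann map of $\Omega$ as $H=\alpha f+\beta$. On a fibre of $E/\Gamma$, the triple $(\alpha,\beta,f)$ has distribution $|Y|\lambda\otimes P_Y$, after a universal normalization. Choose $\chi$ with $\int\alpha^2\chi\,d\lambda=-1$ and $\int\alpha\beta\chi\,d\lambda=0$. Let $\Phi$ be the rotation average of $\chi(\alpha,\beta)\Psi(f)$, regarded as a function on $E/\Gamma$.

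For $\gamma\in G\setminus\{1\}$ let $c_\gamma$ be the lower left entry of its matrix in $SL_2(\C)$. Up to a quadratic polynomial, the pullback of the vector field $w^3$ by $\gamma$ is $-c_\gamma^{-4}/(w-\gamma^{-1}\infty)$. Define a holomorphic vector field $L$ on $E/\Gamma$ by
$$Lh=h^3+V^1\circ h,\qquad V^1(w)=-\sum_{\gamma\ne1}\frac{c_\gamma^{-4}}{w-\gamma^{-1}\infty}.$$
On the support of $\Phi$, and for a fixed large $M$, this is the deformation with coefficient $\sum_{\gamma\in G}\gamma^*\mu^0$. The term $V^1$ is the Cauchy transform of $\mu^1=\sum_{\gamma\ne1}\gamma^*\mu^0$. By \eqref{res} and \eqref{pair}, the fibre integral of the projection of $\Phi L$ to $B$ is $\xi_2[\Psi]$. Hence $\dv_{dq}\xi_2[\Psi]$ is the fibre integral of $L\Phi+\Phi\dv L$. In view of \eqref{13}, it suffices to show that
$$L\Phi=\cV\Phi+o(1),\qquad\dv L=o(1),$$
uniformly for $q\in B_r$ and $(\alpha,\beta)$ in a compact set.

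\emph{The derivative of $\Phi$.} The quasidisc $h(\D)$ is bounded and has diameter at least $2|\alpha|$. We can therefore move the base point so that $|h'(0)|\ge c$. The quasiconformal extensions of $h$ and $H$ then belong to a fixed compact family.

The systole of $Y$ is at least $e^{-2r}$ times that of $X$. So the terms of $\mu^1$ have disjoint supports, contained in $H(\{|z|>1-o(1)\})$. By \eqref{hi} these supports have total area $o(1)$. The contribution of $\mu^1$ to \eqref{var} is thus $o(1)$ on $|z|=1/2$, and so is its contribution to each Taylor coefficient of $H$. The same holds for the moments of $K$, since $\|\partial V^1\|_{L^2}=\|\mu^1\|_{L^2}=o(1)$. This proves the first claim.

\emph{The divergence in $j$.} A fixed holomorphic vector field on the plane preserves $|h'(0)|^{-6}dj$. So $w^3$ contributes nothing. The $2$-jet of $V^1\circ h$ at $0$ is a holomorphic function of $j$, and it is $o(1)$ on a polydisc of fixed size. By Cauchy's estimate it contributes $o(1)$.

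\emph{The divergence in $q$.} We have $(w^3+V^1)'''=6\sum_{\gamma\in G}\gamma'^2$. Hence $Lq=6\Theta(h'^2)$, where $\Theta$ is the Poincar\'e series of $\Gamma$. If $q$ varies by $\psi\in\cQ$ while $j$ is fixed, then
$$h'(z)\dot h'(z)=h'(z)^2\int_0^z\frac{h(z)-h(\zeta)}{h'(\zeta)}\,\psi(\zeta)\,d\zeta .$$
The reproducing kernel of $\cQ$ is
$$\mathcal K_\Gamma(\zeta,z)=\sum_{\gamma\in\Gamma}\mathcal K(\gamma\zeta,z)\gamma'(\zeta)^2,\qquad\mathcal K(\zeta,z)=\frac3\pi(1-\zeta\bar z)^{-4}.$$
After unfolding the Poincar\'e series, the trace of $\psi\mapsto12\Theta(h'\dot h')$ is
\begin{equation}\label{trace}
12\int_\D(1-s)^2h'(z)^2\int_0^z\frac{h(z)-h(\zeta)}{h'(\zeta)}\,\mathcal K_\Gamma(\zeta,z)\,d\zeta\,dA(z).
\end{equation}

When the systole is at least $1$, we have $|\mathcal K_\Gamma|\le C(1-|\zeta|)^{-2}(1-|z|)^{-2}$. As it tends to infinity, $\mathcal K_\Gamma\to\mathcal K$ locally uniformly. Quasisymmetry gives $|h(z)-h(\zeta)|\le C(1-|\zeta|)|h'(\zeta)|$ for $\zeta\in[0,z]$. So the part of \eqref{trace} over $|z|>\rho$ is at most $C\int_{|z|>\rho}(1+d)|h'|^2dA$. As in \eqref{hi}, this is uniformly small for $\rho$ near $1$.

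On $|z|\le\rho$ we may replace $\mathcal K_\Gamma$ by $\mathcal K$, and then the integral vanishes exactly. Indeed, the term $\zeta^k\bar z^k$ of $\mathcal K$ produces a radial weight times $\bar z^k$ times a holomorphic function that is $O(z^{k+2})$. Thus $\dv L=o(1)$.
\end{proof}

\section{An area estimate}\label{s:area}

The purpose of this section is to show that area cannot accumulate at the boundary of $\D$ in finite time. The bounds of the form $m\log(1/m)$ play the role of the infinitesimal area distortion inequality of \cite[Chapter 13]{AIM}. All maps $f$ here belong to some $\Sigma_r$, but the constants do not depend on $r$. Put
$$\sigma(w)=\sum_{n\ge2}\frac{|\partial V_n(w)|^2}{n^3-n},\qquad U=K\cup f(\{|z|>3/4\}).$$

\begin{lemma}\label{l:sigma}
We have $\sigma(f(z))\le C(1+d)$ for $|z|>3/4$. If $0\le\chi\le1$ is supported in $U$ and $\int\chi\,dA=m$, then
$$\int\chi\sigma\,dA\le Cm\log\frac Cm,\qquad\int\chi\,|\partial V[\mu]|\,dA\le C\|\mu\|_\infty\,m\log\frac Cm .$$
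\end{lemma}

\begin{proof}
By \eqref{V}, on $U$ the function $\partial V[\mu]$ is the Beurling transform of $f_*(\mu1_{\{|z|>1/2\}})$, up to an error of at most $C\int|\mu|\,dA$. The Beurling transform has $L^p$ norm $O(p)$ for $p\ge2$. H\"older's inequality with $p=\log(C/m)$ gives the last bound.

Let $\Delta(w)=\operatorname{dist}(w,K)$. The number $\sigma(w)$ is the supremum of $|\partial V[\mu](w)|^2$ over harmonic $\mu$ with $\|\mu\|=1$. Such $\mu$ are bounded, together with their hyperbolic gradients. Hence the disc $B(w,\Delta(w)/100)$ contributes $O(1)$ to the Beurling transform. Outside this disc, the Cauchy--Schwarz inequality and Koebe's theorem apply, and we get
$$\sigma(w)\le C+C\int_{f(\{|z|>1/2\})}\frac{\Delta(\zeta)^2\,dA(\zeta)}{(|\zeta-w|+\Delta(\zeta)+\Delta(w))^4}.$$
This is at most $C\log(C/\Delta(w))$, which proves the first bound. Integrating against $\chi$, we obtain at most $Cm$ plus $C$ times the integral of the maximal function of $\chi$ over a fixed disc. That integral is at most $Cm\log(C/m)$.
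\end{proof}

The expansion defining $P_n$ gives $\bL_nP_n=-2nw$, and so
\begin{equation}\label{LLK}
\cL_n\bL_n|K|=\int_K|P_n'|^2dA-2n|K| .
\end{equation}
By Lemma \ref{l:sigma} and \eqref{drift}, $\cG^\rho|K|$ is bounded uniformly in $\rho$ and $f$. As $\rho\to1$ it converges uniformly on each $\Sigma_r$. Indeed, by \eqref{V} and \eqref{ker} its tail is at most $C\int_{|z|>\rho}(1+d)(1+|f'|^2)\,dA+o(1)$. We call the limit $\cG|K|$.

Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$. For $R\ge2$ set
$$W_R=\int_\D\psi(d/R)\,|f'|^2dA .$$
By the area formula,
\begin{equation}\label{series}
W_R+|K|=\text{const}-\sum_kc_k(R)|b_k|^2 ,
\end{equation}
where the $c_k(R)$ decay exponentially in $k$. So $\cG W_R$ is defined.

\begin{proposition}\label{p:area}
There is a constant $C_0$ such that for all $R\ge2$,
$$\cG W_R+C_0R\,\partial_RW_R\le C_0W_R\log\frac{C_0}{W_R}+\frac{C_0}R .$$
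\end{proposition}

\begin{proof}
Let the point $z$ move by \eqref{u}. This extends $\cL_n$ to
$$\mathsf L=\cL_n+\bar z^{n-1}p_n\partial_z-\bar z^{n+1}\partial_{\bar z}.$$
For $w=f(z)$ we have $\mathsf Lw=V_n(w)$ and $\bar{\mathsf L}w=0$. A direct computation gives $[\bar{\mathsf L},\mathsf L]z=\theta_nz$, where
$$\theta_n=s^{n-2}\big((n-1)p_n^2+sp_n'(p_n-s)+(n+1)sp_n\big),\qquad\theta_n(1)=2n .$$
Since $\cN f=f+zf'$, it follows from \eqref{witt} that
$$\bar{\mathsf L}\mathsf Lw=-2nw+Z_n,\qquad Z_n=(\theta_n-2n)zf'(z).$$

Put $\chi=\psi(d/R)$, viewed also as a function of $w\in\Omega$. Apply the Lie derivatives $\bar{\mathsf L}$ and $\mathsf L$ to the form $\frac i2\chi\,dw\wedge d\bar w$. We obtain
\begin{equation}\label{LLW}
\begin{split}
\cL_n\bL_nW_R=\int_\Omega\Big(&\mathsf L\bar{\mathsf L}\chi+2\re(\overline{\partial V_n}\,\mathsf L\chi)-\bar Z_n\,\partial_{\bar w}\chi\\
&+\chi\,(|\partial V_n|^2-|\bar\partial V_n|^2)\Big)\,dA(w)-2nW_R .
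\end{split}
\end{equation}
No regularity of $\partial\Omega$ is needed here. By Stokes' theorem, $W_R+|K|$ is an integral over the compact annulus on which $\chi$ varies. We differentiate that integral, undo Stokes' theorem using $V_n\in W^{1,2}_{\rm loc}$, and subtract \eqref{LLK}.

Let $x=n(1-s)$. We have $\mathsf Ld=\bar z^nn\big(1+\frac12(n-1)(1-s)\big)$. For $s\ge1/2$ the explicit formulas give
$$|\mathsf Ld|\le Cne^{-x/4},\qquad|\mathsf L\bar{\mathsf L}d|\le Cn^2e^{-x/4},\qquad|\theta_n-2n|\le Cn\min(1,x).$$
Therefore
$$\sum_{n\ge2}\frac1{n^3-n}\Big(|\mathsf Ld|^2+|\mathsf L\bar{\mathsf L}d|+\frac{|\theta_n-2n|}{1-s}\Big)\le C(1+d).$$
Where $\chi$ varies we have $R\le d\le2R$, and $\sigma\le CR$ by Lemma \ref{l:sigma}. Sum \eqref{LLW} with the weights $t_n(\rho)/(n^3-n)$. The first line contributes at most
$$C\int\psi'(d/R)|f'|^2dA+C/R .$$
The second line contributes at most $\int\chi\sigma\,dA\le CW_R\log(C/W_R)$.

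The drift in $\cG^\rho$ is the harmonic projection $\mu$ of a truncation of \eqref{drift}, so it is bounded. Its field $u$ is log-Lipschitz and tangent to the circle. It thus changes $d$ at a rate of at most $C(1+d)$. Its contribution is at most
$$C\int\psi'(d/R)|f'|^2dA+2\int\chi\,|\partial V[\mu]|\,dA ,$$
and Lemma \ref{l:sigma} bounds the second term. Finally $R\,\partial_RW_R\le-\int\psi'(d/R)|f'|^2dA$, which absorbs the terms containing $\psi'$. Let $\rho\to1$.
\end{proof}

\section{An entropy estimate}\label{s:ent}

We now prove Theorem \ref{est}. Fix $\delta$, and write $\nu_t=\nu_t^{X,\delta}$ and $\E_t$ for integration against $v_t\,dm$. The symbol $o(1)$ refers to the systole tending to infinity, uniformly for bounded $t$. Constants do not depend on $X$, nor on $\delta$ unless indicated.

\subsection*{The entropy is bounded}
By Nehari's theorem, $B$ lies in the Euclidean ball of radius $6\sqrt{|Y|}$ in $\cQ$. Since $c_M\cI\le0$, this gives
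\begin{equation}\label{up}
m_0(B)\le C^g .
\end{equation}

Conversely, $\{\|q\|_\infty\le1\}$ has volume at least $C^{-g}$. To see this, note that $(1-s)^2|q|$ is $C\|q\|_\infty$-Lipschitz in the hyperbolic metric. So $\|q\|_\infty$ is at most twice the maximum of this function over a suitable net of $Cg$ points. Take an isotropic Gaussian vector in $\cQ$ with a small fixed variance per coordinate. By the bound on $\mathcal K_\Gamma$, the real and imaginary parts of $(1-s)^2q$ at a net point each lie in $[-\frac14,\frac14]$ with probability at least $\frac12$. By \v Sid\'ak's inequality \cite{Si}, all of them do so with probability at least $2^{-Cg}$. The Gaussian density is at most $C^g$, and the claim follows.

By the Ahlfors--Weill theorem, $d_T\le C\sqrt\delta$ on the initial set. The area theorem for maps with a quasiconformal extension gives $a(f_J)\le\delta$ there. In particular $\nu_0$ tends to the point mass at $1/z$ as $\delta\to0$.

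Let $\mathcal H(t)=\int v_t\log v_t\,dm$. The lower volume bound gives
$$\mathcal H(0)\le3(g-1)\log(1/\delta)+Cg .$$
Jensen's inequality and \eqref{up} give $\mathcal H(t)\ge\delta^3g\,\E_td_T-Cg$. The entropy decreases at the rate $I(t)=2\int\|\partial v_t\|^2v_t^{-1}dm$. Hence
\begin{equation}\label{diss}
\int_0^\infty I(t)\,dt\le3(g-1)\log\frac1\delta+Cg,\qquad\E_td_T\le C_\delta .
\end{equation}

\subsection*{Integration by parts}
Let $\eta=\min(1,(r-d_T)_+)$. By \eqref{diss}, $\E_t(1-\eta)\le C_\delta/(r-1)$. Suppose that $\xi=\sum\xi_n[\Psi_n]$ is a finite sum whose Teichm\"uller norm is at most $\Lambda$ on $B_r$. The functions $\eta$ and $d_T$ are $1$-Lipschitz, so Proposition \ref{p:div} gives
\begin{equation}\label{ibp}
\Big|\frac1{|Y|}\int\eta\,\xi(v_t)\,dm+\E_t\Big[\eta\,P_Y\Big(\sum\cW_n\Psi_n\Big)\Big]\Big|\le C\Lambda\delta^3+o(1).
\end{equation}
For any $(1,0)$ field $\xi$, the Cauchy--Schwarz inequality gives
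\begin{equation}\label{cs}
\Big|\int\xi(v_t)\,dm\Big|^2\le\tfrac12I(t)\,\E_t\|\xi\|^2 .
\end{equation}
Take $\xi=\xi_2[\Psi]$ for a polynomial $\Psi$, use \eqref{wp}, and let $r\to\infty$ after the systole. This yields
\begin{equation}\label{fisher}
\frac{I(t)}{g-1}\ge\frac{\big(|\nu_t(\cW_2\Psi)|-C_\Psi\delta^3-o(1)\big)_+^2}{\nu_t(|\Psi|^2)} .
\end{equation}

\subsection*{The evolution equation}
Let $F$ be a real polynomial or $F=|K|$. We claim that for $t_1<t_2\le T$,
\begin{equation}\label{aFP}
\Big|\nu_{t_2}(F)-\nu_{t_1}(F)-\int_{t_1}^{t_2}\nu_t(\cG F)\,dt\Big|\le C_FT\delta^3+o(1).
\end{equation}

The field \eqref{u} has $\partial u(0)=0$. By M\"obius covariance, every harmonic deformation thus preserves hyperbolic area, and the measure $dJ$, to first order. This is Ahlfors' lemma. So the derivative of $|Y|P_Y(F)$ along a harmonic $\mu$ is the integral, over frames modulo $G$, of $\int J^*\mu\cdot k_F\,dA$. After unfolding, we see that its $(1,0)$ gradient $\xi_F$ is represented by
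\begin{equation}\label{grad}
\int J_*\Big(\frac\pi2(1-s)^2\,\overline{k_F(f_J;z)}\Big)\,dJ .
\end{equation}

The quantity $(1-s)|f_J'(z)|$ is symmetric in the two points $J(0)$ and $J(z)$. When \eqref{grad} is evaluated at a point, we may therefore exchange that point with the centre of the frame. For polynomial $F$, \eqref{ker} then bounds \eqref{grad} by $C_F(1+T_{1/2})\le C_F$, on all of $B$. In the same way, by \eqref{hi}, the part of \eqref{grad} coming from $|z|>\rho$ tends to zero uniformly on $B_r$. This last statement also holds for $F=|K|$.

For $F=|K|$ the bound that is uniform on $B$ requires cancellation. We have
$$|Y|\,P_Y(|K|)=\int_{(h(\D)\times\Omega)/G}|x-y|^{-4}\,dA(x)\,dA(y).$$
The complex linear derivative of the logarithm of this density along $\mu$ is
$$-\frac1\pi\,{\rm p.v.}\!\int\mu(\zeta)\,\frac{(x-y)^2}{(\zeta-x)^2(\zeta-y)^2}\,dA(\zeta).$$
Unfold, and evaluate in a frame with $\zeta=\infty$. The derivative of $|Y|P_Y(|K|)$ is then the pairing of $\mu$ with a quadratic differential, not necessarily holomorphic, whose value in that frame is
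$$-\frac1\pi\int_K{\rm p.v.}\!\int_\Omega\frac{dA(y)\,dA(x)}{(\bar x-\bar y)^2}=\frac1\pi\int_K{\rm p.v.}\!\int_K\frac{dA(y)\,dA(x)}{(\bar x-\bar y)^2}.$$
The Beurling transform is an isometry of $L^2$, so this has modulus at most $|K|\le\pi$.

In both cases $\xi_F$ has a representative bounded by $C_F$. In particular $P_Y(F)$ lies in the domain of the Dirichlet form, and
$$\frac d{dt}\nu_t(F)=-\frac2{|Y|}\re\int\xi_F(v_t)\,dm .$$
The part of \eqref{grad} coming from $|z|<\rho$ represents $\sum_nt_n(\rho)(n^3-n)^{-1}\xi_n[\bL_nF]$. This series converges geometrically. Let $\xi$ be a long partial sum of it. We can choose $\rho$ and the partial sum so that, on $B_r$, the field $\xi_F-\xi$ has an arbitrarily small bounded representative, and the corresponding partial sum of $\cG^\rho F$ is arbitrarily close to $\cG F$.

Write
$$\xi_F=\eta\xi+\eta(\xi_F-\xi)+(1-\eta)\xi_F .$$
Apply \eqref{ibp} to the first term, with $\Lambda=C_F+1$. Apply \eqref{cs} and \eqref{diss} to the other two, noting that a field with a representative bounded by $\tau$ has $\|\cdot\|^2\le Cg\tau^2$. Letting $r\to\infty$ after the systole proves \eqref{aFP}, and with it (a).

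\subsection*{No area is lost}
For $F=|b_k|^2$, the constant $C_F$ and the bound on $\cG F$ grow at most polynomially in $k$. This follows by taking $|\zeta|=1-1/(2k)$ in the proof of \eqref{ker}. By \eqref{series}, the estimate \eqref{aFP} therefore holds for $W_R$, locally uniformly in $R$. It also holds for $\partial_RW_R$, so by Riemann sums we may let $R$ depend on time.

Take $R(t)=R_0e^{C_0t}$ and $y(t)=\nu_t(W_{R(t)})$. Proposition \ref{p:area} and Jensen's inequality give
$$y(t)\le y(0)+\int_0^tC_0\,y\log\frac{C_0}y\,d\tau+\frac{C_0T}{R_0}+C_{R_0,T}\,\delta^3+o(1).$$
Here $y(0)\le C(e^{-R_0}+\delta)$. By Osgood's lemma, $\sup_{t\le T}y(t)\to0$ if we let first the systole tend to infinity, then $\delta\to0$, and then $R_0\to\infty$. Since $T_\rho\le W_{R(t)}$ for $\rho$ near $1$, this proves (b).

\subsection*{The initial layer}
The bound \eqref{diss} diverges as $\delta\to0$. We show that the divergent part is spent before time $1$.

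Applying \eqref{aFP} to $|K|$ gives $\nu_t(a)\le C(t+\delta)+o(1)$ for $t\le1$. The generating function before \eqref{ker} gives $\pi k_{b_1}=[f'^2]_+$, whose $L^1$ norm is at most $C\sqrt a$. We also have $\bL_nb_1=-\delta_{n2}$ and $|b_1|\le\sqrt a$. Hence
$$\cG|b_1|^2=2\sum_{n\ge2}\frac{|\bL_nb_1|^2+|\cL_nb_1|^2}{n^3-n}+2\re(\bar b_1\cG b_1)\le\frac13+C\sqrt a .$$
By \eqref{aFP} again,
$$\nu_t(|b_1|^2)\le\frac t3+\delta+C(t+\delta)^{3/2}+o(1),\qquad t\le1 .$$

Now use \eqref{fisher} with $\Psi=\bar b_1$, for which $\cW_2\Psi=-1+\frac12c_L|b_1|^2$. We get
$$\frac{I(t)}{g-1}\ge\frac3{t+3\delta}-\frac C{\sqrt{t+\delta}}-o(1),\qquad t\le1 .$$
The integral of the right side over $[0,1]$ is at least $3\log(1/\delta)-C-o(1)$. This cancels the divergent term in \eqref{diss}, and leaves
$$\frac1{g-1}\int_1^\infty I(t)\,dt\le C+o(1),$$
with $C$ independent of $\delta$. Together with \eqref{fisher} for $\Psi=F$, this proves (c).

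Only countably many $F$, $T$ and $R_0$ need be considered. A diagonal argument therefore turns the iterated limits into a single limit along any $\delta_k\to0$ that is slow enough. This proves Theorem \ref{est}, and hence Theorem \ref{main}. \qed

\end{document}
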